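# Inference for linear functionals in high-dimensional generalized estimating equations beyond square-root sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xia and Shojaie proved asymptotic normality of a one-step estimator of a linear functional in high-dimensional generalized estimating equations. Their theorem requires $s_0\max(s_0,s')\log p=o(n^{1/2})$, where $s_0$ and $s'$ are the sparsities of the regression vector and of the projection direction. Other debiasing results for nonlinear links stop at $s_0\log p=o(n^{1/2})$. We show that the variance function, which is part of the model, can be used to pass this barrier. For non-binary outcomes, sub-Gaussian covariates and working independence, with arbitrary dependence within subjects, we construct a root-$n$ asymptotically normal estimator when
$$s_0\log p=o(n^{3/4}),\qquad s'\log p=o(n^{1/2}).$$
Both exponents are sharp. For Poisson-type variance functions, the minimax rate is
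$$n^{-1/2}+\frac{\min(s_0,s')\log p}{n}+\Big(\frac{s_0\log p}{n}\Big)^2 .$$
The restrictions on the outcome and on the working correlation cannot be removed: without either one, the square-root barrier returns even when $s'=1$. A polynomial-time version of the estimator is valid for $s_0\log p=o(n^{2/3})$.

## 1 Introduction

Longitudinal omics studies record repeated outcomes on a moderate number of subjects, together with thousands of molecular measurements. Both the effect of one marker and the risk score of a new patient are linear functionals $\theta^0=\xi^T\beta^0$ of a high-dimensional regression vector. Since many markers may each have a small effect, it is important to know how many nonzero coefficients can be tolerated by a confidence interval of length $n^{-1/2}$.

Xia and Shojaie (2022) studied this problem for generalized estimating equations (GEE) with a canonical link and a known variance function. Let $S^0$ be the sensitivity matrix, and suppose that $\beta^0$ and $\omega^0=(S^0)^{-1}\xi$ have $s_0$ and $s'$ nonzero entries. Their main theorem gives asymptotic normality when
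$$\max(s_0,s'\|\omega^0\|_1)\,\|\omega^0\|_1\big[s_0\{\log(p)/n\}^{1/2}+r_n\big](\log p)^{1/2}\to0,$$
where $r_n$ is the error of the estimated working correlation. Even when $s'=1$, this requires $s_0\ll n^{1/4}$.

The literature suggests two candidates for the true limit on $s_0\log p$. One is $n^{1/2}$, the usual condition for generalized linear models. The other is about $n$, which is attainable in the Gaussian linear model when $\omega^0$ is sparse. We show that for count outcomes under working independence the answer is $n^{3/4}$.

The upper bound uses two ideas. First, squared residuals carry information about the squared error of an initial estimator. Using them removes the quadratic bias of the one-step estimator and gives the exponent $2/3$. The remaining bias is cubic, and a mean and variance model supplies no third-moment equation to remove it. The second idea is that the third moments of every sub-Gaussian vector have a special matrix representation. As a result, the cubic bias is controlled by a small family of linear functionals of the initial error, and the initial estimator can be adjusted to make all of them small.

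Section 2 describes the procedure, and Section 3 gives its limiting distribution and the matching lower bounds. Assumptions are collected in Appendix A and proofs in Appendix B.

### Related literature

For generalized linear models, van de Geer et al. (2014) assume sparsity of both the regression vector and the inverse information. Guo et al. (2021) and Cai, Guo and Ma (2023) avoid the second assumption for binary outcomes. For correlated data, see Fang, Ning and Li (2020), and Huey (2025), whose theorem for clustered linear models assumes $\max(s_0,s')\log p=o(n^{1/2})$. All these results need at least $s_0\log p=o(n^{1/2})$. When the projection direction is unrestricted, the error $s_0\log(p)/n$ is unavoidable (Cai and Guo, 2017; see Xie and Huang, 2026, for general loadings).

In linear models, a sparse projection direction permits a much larger $s_0$ (Javanmard and Montanari, 2018; Bellec and Zhang, 2022; Bradic, Fan and Zhu, 2022). Liu, Wang and Wang (2023) obtain a result of this kind for treatment effects. These works do not cover coefficients under a nonlinear link. The higher-order corrections of Chang and Kuchibhotla (2026) require no sparsity, but need dimension smaller than $n$.

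Our corrected residual is related to projected scores (Waterman and Lindsay, 1996) and higher-order orthogonality (Mackey, Syrgkanis and Zadik, 2018; Bonhomme, Jochmans and Weidner, 2024). The balancing weights follow Javanmard and Montanari (2014) and Guo et al. (2021). Our representation of third moments builds on two ideas from probability. One is the convex-order form of the sub-Gaussian comparison theorem (van Handel, 2025), which uses a tensorization argument of J. Liu. The other is the log-concave coupling of Hua, Song and Tudose (2026). We prove the versions that we need.

## 2 Inference Beyond Square-Root Sparsity

### 2.1 Preliminaries

For a vector $u$, let $\|u\|_{(d)}$ be the largest Euclidean norm of a subvector with $d$ entries. For a matrix $B$, let $\|B\|$ be the spectral norm, $\|B\|_\infty$ the largest absolute entry, and $\|B\|_{(d)}$ the largest spectral norm of a $d\times d$ submatrix. The sub-exponential and sub-Gaussian norms are $\|\cdot\|_{\psi_1}$ and $\|\cdot\|_{\psi_2}$. Dots denote derivatives. Constants $c,C>0$ depend only on the fixed quantities in Appendix A.

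### 2.2 Generalized estimating equations and target of inference

Subject $i=1,\dots,n$ has outcomes $Y_{i1},\dots,Y_{im}$ and an $m\times p$ covariate matrix $X_i$ with rows $x_{ij}^T$. With $\eta_{ij}=x_{ij}^T\beta^0$, the model is
$$E(Y_{ij}\mid X_i)=\mu(\eta_{ij}),\qquad \operatorname{var}(Y_{ij}\mid X_i)=v\{\mu(\eta_{ij})\}=\dot\mu(\eta_{ij}).\tag{1}$$
The target is $\theta^0=\xi^T\beta^0$, where $\|\xi\|_2=1$. For a fixed positive definite working correlation matrix $\bar R$, and $G_i=\operatorname{diag}\{\dot\mu(\eta_{ij})\}$, put
$$S^0=E(X_i^TG_i^{1/2}\bar R^{-1}G_i^{1/2}X_i),\qquad \omega^0=(S^0)^{-1}\xi .$$
We are given positive integers $s_0\ge\|\beta^0\|_0$ and $s'\ge\|\omega^0\|_0$.

In the construction we take $\bar R=I$, which places no restriction on the true dependence within subjects. We also take $s'\le s_0$, enlarging $s_0$ if necessary. The linear predictors lie in the interior of a known interval $J'$, and we require
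$$\ddot v\ne-2\quad\text{on }\mu(J').\tag{V}$$
Among exponential families with quadratic variance function, (V) excludes only the Bernoulli family.

Set aside four folds of $n_0$ subjects each, where $n/\log n\le n_0\le n/5$. The other $n_1=n-4n_0$ subjects form the main sample. Write $\mathbb P_l h=n_0^{-1}\sum_{i\in\text{fold }l}\sum_jh_{ij}$, and set
$$\lambda=\{\log(p)/n_0\}^{1/2},\qquad \delta=s_0^{1/2}\lambda,\qquad \epsilon=(s')^{1/2}\lambda+\delta^2 .$$
The tuning constants $C_1,\dots,C_6$ below are chosen in order, each sufficiently large.

### 2.3 Initial estimators

On fold 1, minimize the working-independence negative quasi log-likelihood plus $C_1\lambda\|\beta\|_1$. For this step, $\mu$ is continued along its tangent lines outside $J'$. Keep the $s_0$ entries of largest magnitude to obtain $\hat\beta$.

From now on, a fitted linear predictor is projected onto $J'$ whenever it is used as the argument of a function. Put $\hat\eta_{ij}=x_{ij}^T\hat\beta$ and $r_{ij}=\{Y_{ij}-\mu(\hat\eta_{ij})\}/\dot\mu(\hat\eta_{ij})$. We estimate the sensitivity matrix with a first-order correction:
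$$\hat S=\mathbb P_2\big[\{\dot\mu(\hat\eta)+\ddot\mu(\hat\eta)r\}xx^T\big].$$
Minimize $\|\omega\|_1$ subject to $\|\hat S\omega-\xi\|_{(s')}\le C_2\epsilon$, and keep the $s'$ entries of largest magnitude to obtain $\hat\omega$.

We also use ordinary debiased estimators. For a loading $y\in\mathbb R^p$, use the covariates of fold 4 to choose weights satisfying
$$\max_{i,j}|a_{ij}(y)|\le C_3\|y\|_2,\qquad \|\mathbb P_4\{a(y)x\}-y\|_\infty\le C_3\lambda\|y\|_2,\tag{2}$$
and set $\hat L(y)=y^T\hat\beta+\mathbb P_4\{a(y)r\}$.

### 2.4 One-step estimator via corrected estimating equations

For a trial predictor $\eta$, let $e=Y-\mu(\eta)$ and evaluate $v$ and its derivatives at $\mu(\eta)$. Define
$$q(Y,\eta)=\frac{e^2-v-\dot v e}{(1+\ddot v/2)v^2},\qquad \phi(Y,\eta)=e+\tfrac12v\dot v\,q(Y,\eta),$$
$$\kappa(\eta)=\frac v6\Big(\dot v^2-2v\ddot v+\frac{v\,\dot v\,v^{(3)}}{2+\ddot v}\Big).$$
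For the log link, $\phi=\{Y(Y-1)/\mu-\mu\}/2$ and $\kappa=\mu/6$.

We use $\phi$ in place of the usual residual. If the initial estimator has error $z$, the leading bias that remains is the cubic form
$$T(z)=\sum_{j=1}^mE\{(x_{1j}^T\omega^0)\kappa(\eta_{1j})(x_{1j}^Tz)^3\}.$$
The next two steps make this bias small.

*Fitting the cubic form.* Let $\mathcal N$ be a union of minimal $1/30$-nets of the unit spheres of all coordinate subspaces of dimension $3s_0$. For $z\in\mathcal N$, let $\hat T(z)$ be the median-of-means estimate formed from
$$\sum_j(x_{ij}^T\hat\omega)\kappa(\hat\eta_{ij})(x_{ij}^Tz)^3,\qquad i\in\text{fold }3,$$
with $\lceil16\log|\mathcal N|\rceil$ blocks. Find symmetric $p\times p$ matrices $\hat A_1,\dots,\hat A_p$ such that
$$\Big\|\sum_k\hat A_k^2\Big\|\le C_4,\qquad \max_{z\in\mathcal N}\Big|\sum_kz_k\,z^T\hat A_kz-\hat T(z)\Big|\le C_5\delta.\tag{3}$$
Let $\mathcal Y$ be a maximal $\delta$-separated subset of $\{(z^T\hat A_kz)_{k\le p}:\|z\|_2\le1\}$.

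*Refining the initial estimator.* Let $\tilde\beta$ be any vector $b$ that satisfies
$$\|b-\hat\beta\|_2+s_0^{-1/2}\|b-\hat\beta\|_1\le C_6\delta,\qquad \big\|\mathbb P_4[x\{Y-\mu(\hat\eta)\}]-\hat S(b-\hat\beta)\big\|_{(s')}\le C_6\epsilon,\tag{4}$$
$$\max_{y\in\mathcal Y}|y^Tb-\hat L(y)|\le C_6(\delta^2+s_0^{-1/2}).\tag{5}$$

Finally, for $i$ in the main sample put $\hat\psi_i=\sum_j(x_{ij}^T\hat\omega)\phi(Y_{ij},x_{ij}^T\tilde\beta)$, and define
$$\tilde\theta=\xi^T\tilde\beta+n_1^{-1}\sum_i\hat\psi_i,\qquad \hat\sigma^2=n_1^{-1}\sum_i\hat\psi_i^2 .$$

### 2.5 Implementation

All the programs are feasible with probability tending to one. If one is infeasible, take its solution to be zero. Programs (3) and (5) are convex but have exponentially many constraints. Omitting them gives the *simplified estimator*, which uses only convex programs of polynomial size.

## 3 Theoretical Justification

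Assumptions 1–5 of Appendix A are in force throughout. Lemmas 1, 2 and 4 and Theorem 1 concern the setting of Section 2, in which $\bar R=I$, $s'\le s_0$ and (V) holds. The upper bounds are uniform over distributions and loadings that satisfy the assumptions.

The first lemma explains the choice of $\phi$. The coefficient of its linear term is the variance at the *true* predictor, which is the weight that appears in $S^0$, and there is no quadratic term.

**Lemma 1.** *Let $Y$ have mean $\mu(\eta)$ and variance $\dot\mu(\eta)$, with $\eta\in J$. Uniformly in $t\in\mathbb R$,*
$$E\,q(Y,\eta-t)=t^2+O(|t|^3),\qquad E\,\phi(Y,\eta-t)=\dot\mu(\eta)t+\kappa(\eta)t^3+O(t^4).$$

**Lemma 2.** *With probability tending to one, the following hold.*

1. *$\|\hat\beta-\beta^0\|_2\le C\delta$.*
2. *$\|\hat S-S^0\|_{(s_0)}\le C\delta$ and $\|\hat\omega-\omega^0\|_2\le C\epsilon$.*
3. *For every $y$, (2) is feasible and $|\hat L(y)-y^T\beta^0-\mathbb P_4\{a(y)\varepsilon\}|\le C\|y\|_2\delta^2$, where $\varepsilon_{ij}=\{Y_{ij}-\mu(\eta_{ij})\}/\dot\mu(\hat\eta_{ij})$.*

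*Parts 1 and 3 need neither (V) nor any condition on $\omega^0$.*

The next lemma is the step from the exponent $2/3$ to $3/4$.

**Lemma 3.** *Let $x\in\mathbb R^p$ satisfy $\|u^Tx\|_{\psi_2}\le1$ for all unit vectors $u$. There are symmetric matrices $A_1,\dots,A_p$ such that*
$$E(x^Tz)^3=\sum_kz_k\,z^TA_kz\quad\text{for all }z,\qquad \Big\|\sum_kA_k^2\Big\|\le C,$$
*where $C$ is a universal constant.*

**Lemma 4.** *With probability tending to one, (3)–(5) are feasible, and $\tilde\Delta=\beta^0-\tilde\beta$ satisfies*
$$\|\tilde\Delta\|_2\le C\delta,\qquad \|S^0\tilde\Delta\|_{(s')}\le C\epsilon,\qquad |T(\tilde\Delta)|\le C(\delta^4+\lambda^{4/3}).$$
*The first two bounds also hold for the simplified estimator.*

Let $\psi_i=\sum_j(x_{ij}^T\omega^0)\phi(Y_{ij},\eta_{ij})$ and $\sigma^2=E\psi_i^2$.

**Theorem 1.** *The estimator satisfies*
$$\tilde\theta-\theta^0=n_1^{-1}\sum_i\psi_i+o_p(n^{-1/2})+O_p\big(s'\lambda^2+s_0^2\lambda^4+\lambda^{4/3}\big).\tag{6}$$
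*Suppose in addition that $\sigma$ is bounded away from zero and*
$$s_0\log p=o(n^{3/4}),\qquad s'\log p=o(n^{1/2}).$$
*If $n_0/n\to0$ sufficiently slowly, then $\hat\sigma/\sigma\to1$ in probability and*
$$n^{1/2}(\tilde\theta-\theta^0)/\hat\sigma\to N(0,1)\quad\text{in distribution}.$$
*The same limit holds for the simplified estimator if $n^{3/4}$ is replaced by $n^{2/3}$.*

Thus $\tilde\theta\pm z_{\alpha/2}\hat\sigma n^{-1/2}$ is an asymptotic $1-\alpha$ confidence interval, where $z_{\alpha/2}$ is the upper $\alpha/2$ standard normal quantile.

We turn to optimality. Consider all distributions satisfying (1), the assumptions and the two sparsity bounds, now allowing any $s'\ge1$. We call $\rho_n$ the *minimax rate* if two statements hold. For every loading, some estimator has error $O_p(\rho_n)$ uniformly. For the first coordinate vector $\xi=e_1$,
$$\liminf_n\ \inf_{\check\theta}\ \sup_P\ P(|\check\theta-\theta^0|\ge c\rho_n)\ge1/4 .$$

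**Theorem 2.** *Suppose that $s_0\le p^{1/2-a}$ for a fixed $a>0$, and that the constant $K$ in the assumptions is sufficiently large.*

*(a) Let $\bar R=I$, let (V) hold, and suppose $\kappa$ is not identically zero on $J$. The minimax rate is*
$$n^{-1/2}+\frac{\min(s_0,s')\log p}{n}+\Big(\frac{s_0\log p}{n}\Big)^2 .$$

*(b) In the setting of (a), suppose $s_0\log(p)/n^{1/2}\to\infty$, and fix $b\in(0,1)$. No pair $(\check\theta,\check\sigma)$ satisfies both $n^{1/2}(\check\theta-\theta^0)/\check\sigma\to N(0,1)$ and $P(0<\check\sigma\le b\sigma)\to1$ along every sequence of distributions in the class with $\sigma$ bounded away from zero.*

*(c) For binary outcomes with the logit link and $\bar R=I$, the minimax rate is $n^{-1/2}+s_0\log(p)/n$ for every $s'\ge1$.*

*(d) Let the link be as in (a), but let $m=2$ and $\bar R\ne I$. The minimax rate is again $n^{-1/2}+s_0\log(p)/n$ for every $s'\ge1$.*

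*All the lower bounds remain true if the conditional correlation matrix of the outcomes is required to be an unknown constant matrix with eigenvalues bounded away from zero.*

**Remark 1.** In case (a), root-$n$ estimation is possible exactly when $\min(s_0,s')\log p=O(n^{1/2})$ and $s_0\log p=O(n^{3/4})$. If $v(\mu)=v_0+v_1\mu+v_2\mu^2$, then $\kappa=v(v_1^2-4v_0v_2)/6$. So (a) covers the Poisson and negative binomial variance functions, and the binomial one with at least two trials. For the Gaussian and gamma variance functions $\kappa=0$. Theorem 1 applies to them, but we do not claim that it is sharp there.

**Remark 2.** Passing the square-root barrier has a cost in variance. For a Poisson outcome, $\operatorname{var}\phi=\mu+1/2$, whereas the ordinary residual has variance $\mu$. Part (b) shows that $\sigma$ cannot be reduced uniformly. Its proof also gives a count model in which the usual GEE variance is unattainable once $s_0\log p\gg n^{1/2}$.

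## 4 Concluding remarks

A sparse projection direction permits root-$n$ inference with many more than $n^{1/2}$ active covariates under a nonlinear link. In the mean and variance model, the limit is $n^{3/4}/\log p$. Parts (c) and (d) of Theorem 2 show that this gain does not extend to binary outcomes or to general working correlation matrices.

The method relies on a correctly specified variance function, including its scale, as assumed by Xia and Shojaie. It also uses sub-Gaussian covariate vectors, which they do not assume, and its tuning depends on the sparsity bounds. We have not studied its finite-sample performance. We do not know whether the range between $n^{2/3}$ and $n^{3/4}$ can be reached in polynomial time.

## Appendix A. Assumptions

Subjects are independent and identically distributed. The cluster size $m$, the function $\mu$, the intervals $J,J'$ and the constants $K,a>0$ are fixed.

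**Assumption 1.** Almost surely, $\|X_i\|_\infty\le K$ and each $\eta_{ij}$ lies in a compact interval $J$ with nonempty interior. Conditionally on $X_i$, $\|Y_{ij}\|_{\psi_1}\le K$.

**Assumption 2.** Almost surely, $\|X_i\omega^0\|_\infty\le K$.

**Assumption 3.** The function $\mu$ is smooth, with $\dot\mu>0$, on a known compact interval $J'$ whose interior contains $J$.

**Assumption 4.** $\lambda_{\min}\{E(X_i^TX_i)\}\ge1/K$, and $\|x_{ij}^Tu\|_{\psi_2}\le K$ for all unit vectors $u$.

**Assumption 5.** $p\ge n$, $\log p=o(n^{1/4})$ and $s_0\log p\le n^{1-a}$.

Assumptions 1–4 correspond to those of Xia and Shojaie, with more smoothness of $\mu$ and with the sub-Gaussian bound added. They imply that the eigenvalues of $S^0$ are bounded above and away from zero, so $\|\omega^0\|_2\le C$. Assumption 5 gives $\delta\log n\to0$.

## Appendix B. Technical proofs

We use four standard results. In each, $g$ is a standard Gaussian vector.

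* **Talagrand's comparison theorem** (Vershynin, 2018, Section 8.6). If $x$ is centered and $\|u^Tx\|_{\psi_2}\le\|u\|_2$ for all $u$, then $E\max_{t\in\mathcal T}t^Tx\le C\,E\max_{t\in\mathcal T}t^Tg$ for every finite set $\mathcal T$, with $C$ universal.
* **Sudakov's inequality** (Vershynin, 2018, Section 7.4). If $\mathcal T$ is $\delta$-separated, then $\delta(\log|\mathcal T|)^{1/2}\le C\,E\max_{t\in\mathcal T}t^Tg$.
* **Gaussian matrix series** (Tropp, 2015, Theorem 4.1.1). For symmetric $p\times p$ matrices, $E\|\sum_kg_kA_k\|\le\{2\|\sum_kA_k^2\|\log(2p)\}^{1/2}$.
* **The Brascamp–Lieb inequality** (1976). A law with a log-concave density relative to the law of $g$ satisfies $\operatorname{var}h\le E\|\nabla h\|_2^2$.

We also use the following fact, obtained by sorting coordinates into consecutive blocks:
$$\text{every }u\text{ is a sum of }d\text{-sparse vectors whose norms total at most }\|u\|_2+d^{-1/2}\|u\|_1.\tag{7}$$

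When treating a fold, we condition on the earlier folds. In the proofs of Lemmas 2 and 4 and of Theorem 1, bounds on random quantities hold with probability tending to one.

### B.1 Proofs of the lemmas

**Proof of Lemma 1.** If $\eta-t\notin J'$, then $|t|$ is bounded away from zero and both expectations are bounded, so the claims hold.

Otherwise put $\mu'=\mu(\eta-t)$ and $M=\mu(\eta)-\mu'$, and evaluate $v$ and its derivatives at $\mu'$. Then $Ee=M=vt+O(t^2)$ and
$$E(e^2-v-\dot ve)=M^2+v(\mu'+M)-v-\dot vM=(1+\ddot v/2)M^2+v^{(3)}M^3/6+O(M^4).$$
This gives the first claim, and also
$$E\phi=M+\frac{\dot v}{2v}M^2+\frac{\dot v\,v^{(3)}}{6v(2+\ddot v)}M^3+O(M^4).$$
Since the link is canonical,
$$\dot\mu(\eta)t=v(\mu'+M)\int_0^M\frac{dw}{v(\mu'+w)}=M+\frac{\dot v}{2v}M^2+\frac{2v\ddot v-\dot v^2}{6v^2}M^3+O(M^4).$$
The difference is $\kappa(\eta-t)t^3+O(t^4)=\kappa(\eta)t^3+O(t^4)$. ∎

**Proof of Lemma 2.** Assumption 4 and Hölder's inequality give $\sum_jE|x_{1j}^Tz|\ge c\|z\|_2$. By symmetrization, contraction and the bounded differences inequality, $\mathbb P_l|x^Tz|$ differs from its mean by at most $C\lambda$, uniformly over $\|z\|_1\le1$. Hence, on each fold,
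$$\|z\|_2\le C\,\mathbb P_l|x^Tz|+C\lambda\|z\|_1\quad\text{for all }z.\tag{8}$$

*Part 1.* By Bernstein's inequality, the score at $\beta^0$ has maximum norm at most $C_1\lambda/2$. The continued mean function has derivative bounded away from zero. The basic inequality for the lasso error $z$ therefore gives
$$\|z\|_1\le4s_0^{1/2}\|z\|_2,\qquad \mathbb P_1(x^Tz)^2\le C\delta\|z\|_2 .$$
By (8) and $\delta\to0$, we get $\|z\|_2\le C\delta$. Keeping the $s_0$ largest entries at most doubles the error.

Write $\Delta=\beta^0-\hat\beta$, which is $2s_0$-sparse, and $t_{ij}=x_{ij}^T\Delta$. Then $r_{ij}=t_{ij}+\varepsilon_{ij}+O(t_{ij}^2)$.

*Part 2.* The weight $w=\dot\mu(\hat\eta)+\ddot\mu(\hat\eta)r$ is sub-exponential, with conditional mean $\dot\mu(\eta)+O(t^2)$. Thus $\|E\hat S-S^0\|\le C\delta^2$.

Truncating $w$ at $C\log n$ changes no observed weight, and changes the mean matrix by $O(1/n)$ in spectral norm. After truncation, for unit vectors $u,u'$ and integers $l\ge2$,
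$$E|w(x^Tu)(x^Tu')|^l\le l!\,C^l(\log n)^{l-2}.$$
Bernstein's inequality and a net of size $\exp(Cd\log p)$ now give, for $d=s'$ and $d=s_0$,
$$\|\hat S-S^0\|_{(d)}\le C(d^{1/2}\lambda+d\lambda^2\log n+\delta^2)\le C(d^{1/2}\lambda+\delta^2).$$

In particular, $\omega^0$ is feasible. The error $z$ of the $\ell_1$ minimizer satisfies $\|z\|_1\le2(s')^{1/2}\|z\|_2$ and $\|\hat Sz\|_{(s')}\le C\epsilon$. By (7),
$$c\|z\|_2^2\le z^T\hat Sz+|z^T(\hat S-S^0)z|\le C\epsilon\|z\|_2+C\epsilon\|z\|_2^2 .$$
So $\|z\|_2\le C\epsilon$, and thresholding again at most doubles the error.

*Part 3.* The vectors $\mathbb P_4(ax)+u$ with $\|a\|_\infty\le C_3$ and $\|u\|_\infty\le C_3\lambda$ form a compact convex set with support function $C_3(\mathbb P_4|x^Tz|+\lambda\|z\|_1)$. By (8), this set contains the Euclidean unit ball. This proves feasibility. The remainder is at most
$$C\|y\|_2(\lambda\|\Delta\|_1+\mathbb P_4t^2)\le C\|y\|_2\delta^2,$$
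where Chebyshev's inequality controls $\mathbb P_4t^2$ about its mean. ∎

**Proof of Lemma 3.** *Reductions.* The quantity $\|\sum_kA_k^2\|^{1/2}$ is a norm on tuples of symmetric matrices. Hence the cubic forms that can be represented with a given bound form a compact set.

If $\bar x=Ex$, centering changes the cubic form by
$$(\bar x^Tz)\,z^T\{3\operatorname{cov}(x)+\bar x\bar x^T\}z,$$
which has a representation of the required kind. We may therefore assume $Ex=0$. By taking conditional expectations on finer and finer finite partitions and using compactness, we may also assume that $x$ takes finitely many values $x_i$, with probabilities $\pi_i>0$.

A concatenation of independent copies of $x$ is sub-Gaussian with a universal constant. Multiply $x$ by a small universal constant, so that Talagrand's comparison holds with constant one for all such concatenations.

*Step 1: a comparison inequality.* We claim that for any vectors $U_i$ and scalars $V_i$,
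$$\sum_i\pi_i(U_i^Tx_i+V_i)\le E\max_i(U_i^Tg+V_i).\tag{9}$$
Fix $\gamma>0$. Let $\mathcal T$ consist of the concatenations $(U_{i_1},\dots,U_{i_N})$ for which $N^{-1}\sum_lV_{i_l}\ge\sum_i\pi_iV_i-\gamma$.

The labels of $N$ independent copies of $x$ meet this condition with probability tending to one. So the expected maximum over $\mathcal T$ for these copies is at least $N\sum_i\pi_iU_i^Tx_i-o(N)$. The Gaussian expected maximum is at most
$$N\Big\{E\max_i(U_i^Tg+V_i)-\sum_i\pi_iV_i+\gamma\Big\}.$$
Letting $N\to\infty$ and then $\gamma\to0$ proves (9).

*Step 2: a coupling.* By (9), the smooth function
$$\Lambda(U,V)=E\log\sum_i\pi_i\exp(U_i^Tg+V_i)-\sum_i\pi_i(U_i^Tx_i+V_i)$$
is bounded below by $\log\min_i\pi_i$. Its gradient therefore tends to zero along the minimizers of $\Lambda+\gamma\|(U,V)\|_2^2$ as $\gamma\downarrow0$.

Given $(U,V)$ and $g$, draw a label $\iota$ with probabilities proportional to $\pi_i\exp(U_i^Tg+V_i)$. The components of $\nabla\Lambda$ are
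$$P(\iota=i)-\pi_i\qquad\text{and}\qquad E(g1\{\iota=i\})-\pi_ix_i .$$
Along the sequence of minimizers, the third moments of $E(g\mid\iota)$ thus converge to those of $x$. By compactness, it suffices to prove the lemma for $x=E(g\mid\iota)$.

*Step 3: the representation.* Put $Z=g-x$ and $\Gamma=E(ZZ^T\mid\iota)$. The probability of each label is a log-concave function of $g$, so the Brascamp–Lieb inequality applies conditionally on $\iota$. It gives $\Gamma\preceq I$ and, for symmetric $B$,
$$\operatorname{var}(Z^TBZ\mid\iota)\le4E(\|BZ\|_2^2\mid\iota)\le4\|B\|_F^2.\tag{10}$$
Since $E(Z\mid\iota)=0$,
$$0=E(g^Tz)^3=E(x^Tz)^3+3E\{(x^Tz)z^T\Gamma z\}+E(Z^Tz)^3.$$
We may therefore take $A_k=-3E(x_k\Gamma)-E(Z_kZZ^T)$, where $k$ indexes coordinates.

Let $u$ be a unit vector. Since $Exx^T\preceq I$, we have $\|E(x\zeta)\|_2^2\le E\zeta^2$ for every scalar random variable $\zeta$. Applying this to the coordinates of $\Gamma u$ gives
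$$\sum_k\|E(x_k\Gamma)u\|_2^2\le E\|\Gamma u\|_2^2\le1.$$
By (10) and the conditional Cauchy–Schwarz inequality, $|E\{(u^TZ)Z^TBZ\}|\le2\|B\|_F$. Hence
$$\sum_k\|E(Z_kZZ^T)u\|_2^2=\|E\{(u^TZ)ZZ^T\}\|_F^2\le4.$$
It follows that $u^T(\sum_kA_k^2)u\le(3+2)^2$. ∎

**Proof of Lemma 4.** *The fitted cubic form.* By Assumption 2, the vector $\{(x_{1j}^T\omega^0)\kappa(\eta_{1j})\}^{1/3}x_{1j}$, formed with the real cube root, is sub-Gaussian. Applying Lemma 3 for each $j$ and summing represents $T$ by matrices that satisfy the first constraint in (3).

For unit $z$, the summands defining $\hat T(z)$ have bounded variance. Their mean differs from $T(z)$ by at most $C(\|\hat\omega-\omega^0\|_2+\|\Delta\|_2)\le C\delta$. By the Chebyshev and Hoeffding inequalities, a median of $B$ block means has error at most $C(B/n_0)^{1/2}$, except with probability $e^{-B/8}$. Since $\log|\mathcal N|\le Cs_0\log p$, a union bound gives $\max_{\mathcal N}|\hat T-T|\le C\delta$. Thus (3) is feasible.

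The cubic form $Q(z)=T(z)-\sum_kz_k\,z^T\hat A_kz$ is then bounded by $C\delta$ on $\mathcal N$. Let $M$ be the norm of its symmetric trilinear form on a coordinate subspace of dimension $3s_0$. Polarization gives $M\le(9/2)(C\delta+3M/30)$, so $M\le C\delta$. By (7),
$$|Q(z)|\le C\delta\,(\|z\|_2+s_0^{-1/2}\|z\|_1)^3\quad\text{for all }z.\tag{11}$$

*The size of $\mathcal Y$.* For $\|z\|_2\le1$, write $y_z=(z^T\hat A_kz)_{k\le p}$. Then $\|y_z\|_2^2\le\sum_k\|\hat A_kz\|_2^2\le C_4$, and
$$E_g\sup_{\|z\|_2\le1}g^Ty_z\le E_g\Big\|\sum_kg_k\hat A_k\Big\|\le C(\log p)^{1/2}.$$
Sudakov's inequality yields $\log|\mathcal Y|\le C\log(p)/\delta^2=Cn_0/s_0$.

*Feasibility of $\beta^0$.* The set $\mathcal Y$ is independent of fold 4. Conditionally on the covariates of that fold, Bernstein's inequality and a union bound give
$$\max_{y\in\mathcal Y}|\mathbb P_4\{a(y)\varepsilon\}|\le Cs_0^{-1/2}.$$
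By Lemma 2, $b=\beta^0$ satisfies (5) and the first constraint in (4).

The score in (4) differs from its mean by at most $C\lambda$ in maximum norm. Its mean differs from $S^0\Delta$ by at most $C\delta^2$ in Euclidean norm. Also, $\|(\hat S-S^0)\Delta\|_{(s')}\le C\delta^2$ by Lemma 2. So $\beta^0$ satisfies the second constraint in (4).

*Conclusion.* Both $\beta^0$ and $\tilde\beta$ are feasible. Subtracting their constraints gives
$$\|\tilde\Delta\|_2+s_0^{-1/2}\|\tilde\Delta\|_1\le C\delta,\qquad \|\hat S\tilde\Delta\|_{(s')}\le C\epsilon,\qquad \max_{y\in\mathcal Y}|y^T\tilde\Delta|\le C(\delta^2+s_0^{-1/2}).$$
By (7) and Lemma 2, $\|(\hat S-S^0)\tilde\Delta\|_{(s')}\le C\delta^2$. This proves the first two claims without using (5).

If $\tilde\Delta\ne0$, take $z=\tilde\Delta/\|\tilde\Delta\|_2$. The vector $y_z$ is within distance $\delta$ of $\mathcal Y$, so $|y_z^T\tilde\Delta|\le C(\delta^2+s_0^{-1/2})$. By (11),
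$$|T(\tilde\Delta)|\le\|\tilde\Delta\|_2^2\,|y_z^T\tilde\Delta|+|Q(\tilde\Delta)|\le C(\delta^4+\delta\lambda).$$
Young's inequality gives $\delta\lambda\le\delta^4+\lambda^{4/3}$. ∎

### B.2 Proof of Theorem 1

Condition on the four folds. Lemma 1, Hölder's inequality and the bound $\|\hat\omega-\omega^0\|_2\le C\delta$ give
$$E\hat\psi_i=\hat\omega^TS^0\tilde\Delta+T(\tilde\Delta)+O(\delta^4).$$
Since $S^0\omega^0=\xi$,
$$E\tilde\theta-\theta^0=(\hat\omega-\omega^0)^TS^0\tilde\Delta+T(\tilde\Delta)+O(\delta^4).$$
The vector $\hat\omega-\omega^0$ is $2s'$-sparse. By Lemmas 2 and 4, the first term is $O(\epsilon^2)=O(s'\lambda^2+\delta^4)$ and the second is $O(\delta^4+\lambda^{4/3})$.

Next, $|\phi(Y,\eta)|\le C(1+Y^2)$, and $\phi(Y,\cdot)$ is Lipschitz with constant $C(1+Y^2)$. Hence $E(\hat\psi_i-\psi_i)^2\le C\delta^2$. The centered average of $\hat\psi_i-\psi_i$ is therefore $o_p(n^{-1/2})$. Since $E\psi_i=0$, this proves (6).

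Under the stated conditions and Assumption 5, the last term of (6) would be $o(n^{-1/2})$ with $n$ in place of $n_0$. It remains so if $n_0/n\to0$ sufficiently slowly, and then $n_1/n\to1$. The $\psi_i$ have bounded fourth moments, so Lyapunov's theorem applies. The same moment bounds give $\hat\sigma^2-\sigma^2\to0$ in probability.

For the simplified estimator, use the bound $|T(\tilde\Delta)|\le C\delta^3$ instead. ∎

### B.3 Proof of Theorem 2

**Upper bounds.** Take $n_0=\lfloor n/5\rfloor$. In every case, Lemma 2 shows that $\hat L(\xi)$ has error $O_p\{n^{-1/2}+s_0\log(p)/n\}$. This settles (c), (d), and (a) when $s'>s_0$. When $s'\le s_0$, the bound in (a) follows from (6).

**Setup for the lower bounds.** The bound $n^{-1/2}$ follows by comparing two intercept-only models in the finitely supported response families used below. It remains to treat each other term when it exceeds $n^{-1/2}$. By Assumption 5, the corresponding sparsity then tends to infinity.

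Except in (d), the $m$ observations of a subject are independent and identically distributed. A covariate row is $(1,z)$, with $z\in\{-1,1\}^{p-1}$. Under the reference law $P_f$, the vector $z$ is uniform, and $Y$ is independent of $z$ with law $f$.

Let $D$ be a uniformly random set of size $k<s_0$, drawn from a pool of at least $p/3$ coordinates of $z$, where $k\to\infty$. Put
$$W=k^{-1/2}\sum_{l\in D}z_l,\qquad u=\varrho W,\qquad \varrho^2\le2\varrho_0^2,\qquad \varrho_0^2=c_0k\log(p)/n,$$
where $c_0$ is a small constant. The linear predictor will be $\theta+u$, so that $\theta^0=\theta$. We need two facts.

*Mixing over $D$.* Suppose that a law has likelihood ratio $\ell_D=\ell(W,Y)$ with respect to $P_f$, and that under $P_f$,
$$E(\ell_D\mid Y)=1,\qquad E(\ell_D-1)^2\le C\varrho^2.\tag{12}$$
Then for $N\le mn$, the mixture over $D$ of its $N$-fold products is within $o(1)$ of $P_f^{\otimes N}$ in total variation.

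To see this, fix $Y$ and expand $\ell_D-1$ in Walsh functions. By symmetry, the coefficient of a subset of $D$ depends only on its size. Among the nonempty subsets of any given size, the fraction contained in $D\cap D'$ is at most $|D\cap D'|/k$. So
$$E\ell_D\ell_{D'}\le1+C\varrho^2|D\cap D'|/k.$$
The hypergeometric moment generating function is bounded by the binomial one (Hoeffding, 1963, Theorem 4). For $c_0$ small enough,
$$1+\chi^2\le E\exp(CN\varrho^2|D\cap D'|/k)\le\exp(3k^2p^{a-1})\to1 .$$

*Tilting the design.* Fix a small $w_0>0$. Let $F_0=1$, and for $1\le j\le d\le3$ let $F_j(u)=u^j+O(|u|^{j+1})$ on $|u|\le w_0$. Suppose that the targets satisfy $m_0=1$ and $m_j=\varrho^j\{EW^j+O(\varrho)\}$. Then there is a density $h(W)$, relative to uniform $z$, such that
$$h=1\{|u|\le w_0\}\{1+O(\varrho)\},\qquad E\{hF_j(u)\}=m_j\quad(0\le j\le d).\tag{13}$$

Indeed, choose continuous, compactly supported functions $H_0,\dots,H_d$ biorthogonal to $1,w,\dots,w^d$ under the standard normal law. Try
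$$h=1\{|u|\le w_0\}\Big\{1+\sum_l\alpha_lH_l(W)\Big\}.$$
Divide equation $j$ in (13) by $\varrho^j$. By the central limit theorem, the matrix of the resulting linear system for $\alpha$ tends to the identity. Its right side is $O(\varrho)$, because $W$ is sub-Gaussian. Thus $\alpha=O(\varrho)$, which proves (13).

Such a density is bounded above, and is bounded away from zero outside a set of vanishing probability. The tilted design therefore satisfies Assumptions 1 and 4.

**Part (a).** Choose an interior point $\eta_0$ of $J$ with $\kappa(\eta_0)\ne0$ and $\ddot\mu(\eta_0)\ne0$. This is possible because $\kappa$ vanishes on any interval where $\ddot\mu$ does.

Choose a law with positive mass on exactly three points, with mean $\mu(\eta_0)$ and variance $\dot\mu(\eta_0)$. For $\eta$ near $\eta_0$, let $f_\eta$ be the unique law on these points with mean $\mu(\eta)$ and variance $\dot\mu(\eta)$. Given $z$, draw $Y$ from $f_{\theta+u}$. By Lemma 1, the functions
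$$F_1(u)=\frac{E_{f_{\theta+u}}\phi(Y,\theta)}{\dot\mu(\theta)},\qquad F_2(u)=E_{f_{\theta+u}}q(Y,\theta),\qquad F_3(u)=\frac{E_{f_{\theta+u}}\phi(Y,\theta)-u\dot\mu(\theta+u)}{\kappa(\theta)}$$
have the form required for (13).

Let $f$ be a law on the same three points, and suppose that
$$E_fq(Y,\theta)=\varrho^2,\qquad E_f\phi(Y,\theta)=O(\varrho^2).\tag{14}$$
Apply (13) with $d=2$, $m_1=E_f\phi(Y,\theta)/\dot\mu(\theta)$ and $m_2=\varrho^2$. The functions $1,\phi,q$ span all functions on three points, so the marginal law of $Y$ is exactly $f$. Hence $\ell_D=h\,f_{\theta+u}(Y)/f(Y)$ satisfies (12).

By symmetry, $x^T\omega^0=\alpha+\alpha'W$ for scalars $\alpha=O(1)$ and $\alpha'$. These satisfy $E\{h\,\dot\mu(\theta+u)W(\alpha+\alpha'W)\}=0$, which gives $\alpha'=O(\varrho)$. Thus Assumption 2 holds, and $\|\omega^0\|_0\le k+1$.

Suppose further that
$$E_f\phi(Y,\theta)=O(\varrho^4).\tag{15}$$
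Since $EW^3=0$, we can then take $d=3$ and also impose $m_3=E_f\phi(Y,\theta)/\kappa(\theta)$. This gives $E\{h\,u\,\dot\mu(\theta+u)\}=0$. By symmetry $S^0e_1$ is then a multiple of $e_1$, so $\|\omega^0\|_0=1$.

Now define $f$ by $E_f\phi(Y,\eta_0)=0$ and $E_fq(Y,\eta_0)=\varrho_0^2$. It is a probability law for large $n$, because it tends to $f_{\eta_0}$. For any laws $f\to f_{\eta_0}$ and any $\theta\to\eta_0$, Lemma 1 and smoothness give
$$\partial_\theta E_f\phi(Y,\theta)\to-\dot\mu(\eta_0),\qquad \partial_\theta E_fq(Y,\theta)\to0.\tag{16}$$
So (14) holds, with $\varrho\sim\varrho_0$, whenever $|\theta-\eta_0|\le\varrho_0^2$. Condition (15) also holds when $|\theta-\eta_0|\le\varrho_0^4$. We make two comparisons:

* With $k=\min(s_0,s')-1$, compare $\theta=\eta_0$ and $\theta=\eta_0+\varrho_0^2$, using (14).
* With $k=s_0-1$, compare $\theta=\eta_0$ and $\theta=\eta_0+\varrho_0^4$, using (14) and (15).

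In each comparison, both mixtures are supported on the model and are within $o(1)$ of the same reference law. No test can distinguish them asymptotically. This proves the two remaining lower bounds in (a).

**Part (b).** Take $k=s_0-1$ and $f$ as above, so that $n^{1/2}\varrho_0^2\to\infty$. Put $N=mn$ and $\tau^2=E_f\phi(Y,\eta_0)^2$, which has a positive limit. Define
$$f'=f\{1+\phi(\cdot,\eta_0)/(\tau N^{1/2})\}.$$
By (16), the equation $E_{f'}\phi(Y,\theta')=0$ has a root with
$$\theta'-\eta_0\sim\frac{\tau}{\dot\mu(\eta_0)N^{1/2}},\qquad E_{f'}q(Y,\theta')\sim\varrho_0^2 .$$
Both pairs $(f,\eta_0)$ and $(f',\theta')$ satisfy (14) and (15). Testing between their mixtures is therefore asymptotically equivalent to testing $f^{\otimes N}$ against $(f')^{\otimes N}$, and hence to testing $N(0,1)$ against $N(1,1)$.

In both mixtures $\sigma^2\sim\tau^2/\{m\dot\mu(\eta_0)^2\}$, so $n^{1/2}(\theta'-\eta_0)/\sigma\to1$. If a pair as in (b) existed, the test that rejects when $\check\theta>\eta_0$ would have limiting size $1/2$ and power at least $\Phi(1/b)>\Phi(1)$, where $\Phi$ is the standard normal distribution function. This contradicts the Neyman–Pearson lemma.

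For the example in Remark 2, use the log link, $\eta_0=0$, and probabilities $1/3,1/2,1/6$ on the points $0,1,3$. Then $\sigma^2\to5/(4m)$, whereas the usual GEE variance tends to $1/m$.

**Part (c).** Fix an interior point $\theta\ne0$ of $J$, and take $k=s_0-1$ and $\varrho=\varrho_0$. Apply (13) to
$$F_1(u)=\frac{u\dot\mu(\theta+u)}{\dot\mu(\theta)},\qquad F_2(u)=\frac{2\{u\dot\mu(\theta+u)-\mu(\theta+u)+\mu(\theta)\}}{\ddot\mu(\theta)},$$
with $m_1=0$ and $m_2=\varrho^2$. The first equation makes $\omega^0$ a multiple of $e_1$.

The marginal law $f$ of the Bernoulli response has mean $\mu(\theta)-\ddot\mu(\theta)\varrho^2/2$. This equals $\mu(\theta')$ for some $\theta'$ with $|\theta'-\theta|\asymp\varrho^2$. Condition (12) holds, and $P_f$ is itself in the model, with $\beta^0=\theta'e_1$ and $\|\omega^0\|_0=1$. The lower bound follows.

**Part (d).** Let $\bar r\ne0$ be the off-diagonal entry of $\bar R$. Under the reference design, half of the coordinates of $z$ are shared by the two visits, and the other half are drawn independently at each visit. Keep $\eta_0$ and $f_\eta$ from (a), and take $k=s_0-1$.

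*First mixture.* Draw $D$ from the visit-specific coordinates, and take $\theta=\eta_0$ and $\varrho=\varrho_0$. Tilt each visit independently by a density proportional to $1\{|u|\le w_0\}e^{\alpha u}$. Draw the two responses conditionally independently, each from $f_{\eta_0+u}$ at its own value of $u$.

Write $\gamma=\dot\mu(\eta_0+u)^{1/2}$, $\mu_1=\dot\mu(\eta_0)$ and $\mu_2=\ddot\mu(\eta_0)$. Then $\omega^0$ is a multiple of $e_1$ if $E(u\gamma^2)=\bar r\,E(u\gamma)E\gamma$ under the tilted law. Uniformly for bounded $\alpha$,
$$E(u\gamma^2)=\varrho_0^2\{\mu_1\alpha+\mu_2+o(1)\},\qquad E(u\gamma)E\gamma=\varrho_0^2\{\mu_1\alpha+\mu_2/2+o(1)\}.$$
The intermediate value theorem gives a bounded solution $\alpha$. Let $f$ be the resulting marginal law of one response. By Lemma 1,
$$E_f\phi(Y,\eta_0)\sim-\frac{\bar r\mu_2}{2(1-\bar r)}\varrho_0^2,\qquad E_fq(Y,\eta_0)\sim\varrho_0^2.$$
Condition (12) holds for each visit. So this mixture is within $o(1)$ of the reference experiment in which each response pair has law $f\otimes f$ and is independent of the covariates.

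*Second mixture.* By (16), there is a root $\theta$ of $E_f\phi(Y,\theta)=0$ with $|\theta-\eta_0|\asymp\varrho_0^2$, and $(f,\theta)$ satisfies (14) and (15). Draw $D$ from the shared coordinates, and use the corresponding tilt $h$ from (a). Both visits have predictor $\eta=\theta+u$, and $\omega^0$ is again a multiple of $e_1$.

Let $\mu_f$ and $v_f$ be the mean and variance of $f$. Give $(Y_1,Y_2)$ the following conditional density relative to $f\otimes f$:
$$\frac{f_\eta(y_1)}{f(y_1)}+\frac{f_\eta(y_2)}{f(y_2)}-1+B(u)\frac{(y_1-\mu_f)(y_2-\mu_f)}{v_f^2},\qquad B(u)=\{\mu(\eta)-\mu_f\}^2+r_0\dot\mu(\eta).$$
Choose $r_0=O(\varrho_0^2)$ so that $E\{hB(u)\}=0$. For small $w_0$ this density is positive. Its marginals are $f_\eta$, and its conditional correlation is the constant $r_0$.

After averaging over the design, the response pair has law exactly $f\otimes f$. So (12) holds with $Y=(Y_1,Y_2)$. The two mixtures are asymptotically indistinguishable, and their targets differ by a quantity of order $s_0\log(p)/n$.

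In all these constructions the conditional correlation matrix is constant and tends to the identity, which proves the last assertion of the theorem. ∎

## References

Bellec, P. C. and Zhang, C.-H. (2022). De-biasing the lasso with degrees-of-freedom adjustment. *Bernoulli* 28.

Bonhomme, S., Jochmans, K. and Weidner, M. (2024). A Neyman-orthogonalization approach to the incidental parameter problem. Preprint.

Bradic, J., Fan, J. and Zhu, Y. (2022). Testability of high-dimensional linear models with nonsparse structures. *Ann. Statist.* 50.

Brascamp, H. J. and Lieb, E. H. (1976). On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22.

Cai, T. T. and Guo, Z. (2017). Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. *Ann. Statist.* 45.

Cai, T. T., Guo, Z. and Ma, R. (2023). Statistical inference for high-dimensional generalized linear models with binary outcomes. *J. Amer. Statist. Assoc.* 118.

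Chang, W. and Kuchibhotla, A. K. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.

Fang, E. X., Ning, Y. and Li, R. (2020). Test of significance for high-dimensional longitudinal data. *Ann. Statist.* 48.

Guo, Z., Rakshit, P., Herman, D. S. and Chen, J. (2021). Inference for the case probability in high-dimensional logistic regression. *J. Mach. Learn. Res.* 22.

Hoeffding, W. (1963). Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* 58.

Hua, D., Song, A. and Tudose, S. (2026). On Talagrand's convexity conjecture. Preprint.

Huey, N. (2025). High-dimensional longitudinal inference via a de-sparsified Dantzig-selector. arXiv:2508.07498.

Javanmard, A. and Montanari, A. (2014). Confidence intervals and hypothesis testing for high-dimensional regression. *J. Mach. Learn. Res.* 15.

Javanmard, A. and Montanari, A. (2018). Debiasing the lasso: optimal sample size for Gaussian designs. *Ann. Statist.* 46.

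Liu, L., Wang, X. and Wang, Y. (2023). Root-n consistent semiparametric learning with high-dimensional nuisance functions under minimal sparsity. arXiv:2305.04174.

Mackey, L., Syrgkanis, V. and Zadik, I. (2018). Orthogonal machine learning: power and limitations. *Proc. ICML*.

Tropp, J. A. (2015). An introduction to matrix concentration inequalities. *Found. Trends Mach. Learn.* 8.

van de Geer, S., Bühlmann, P., Ritov, Y. and Dezeure, R. (2014). On asymptotically optimal confidence regions and tests for high-dimensional models. *Ann. Statist.* 42.

van Handel, R. (2025). On the subgaussian comparison theorem. Preprint.

Vershynin, R. (2018). *High-Dimensional Probability*. Cambridge University Press.

Waterman, R. P. and Lindsay, B. G. (1996). Projected score methods for approximating conditional scores. *Biometrika* 83.

Xia, L. and Shojaie, A. (2022). Inference for linear functionals of high-dimensional longitudinal proteomics data using generalized estimating equations. arXiv:2207.11686.

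Xie, J. and Huang, D. (2026). Linear functional testing with general loadings in sparse regression: separation rates and computational barriers. arXiv:2605.21360.
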